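\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lo}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\diag}{\operatorname{diag}}
\begin{document}
\title{Symmetry and nonexistence of cavitating energy minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the displacement problem of three dimensional compressible elasticity for the stored energy $|F|^p/p+h(\det F)$, $2\le p<3$, with no restriction on the number, position or shape of the cavities. For a supercritical dilation we show that every minimizer is the gradient of a convex function built on nested spheres, and that all its cavities are round. A minimizer with finitely many cavities exists only on a ball, and it is then the radial solution. If one of the three boundary stretches is slightly reduced, then the energy has no minimizer at all, on any domain. Finally we show that, for energies $\sum v_i^p/p+h(\det F)$ with $2<p<3$, the radial solution can fail to be a minimizer and cavitation can begin strictly below the radial critical load.
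\end{abstract}

\section{Introduction}
Ball \cite{Ba} modelled the opening of holes in rubber by minimizing the elastic energy among radial deformations of a ball. Without symmetry the energy is not weakly lower semicontinuous \cite{BM}, and the existence theories therefore add a surface energy \cite{MS,HM} or prescribe the cavitation points \cite{SS00}. This leaves two questions about the elastic energy itself. Does it have a minimizer? Must its minimizers be spherically symmetric?

Sivaloganathan and Spector proved minimality of radial deformations for incompressible balls with one central cavity \cite{SS08}, and for compressible shells with rapidly growing energies \cite{SS10}. Lower bounds on the critical load were obtained in \cite{MSS,BZ,BD}. James and Spector \cite{JS} found energies for which filamentary voids are preferred, and Henao and Serfaty \cite{HS} studied the roundness of interacting cavities at the critical exponent. For that exponent Negr\'on-Marrero and Sivaloganathan \cite{NS} corrected the energy by a null Lagrangian, and raised the question of the symmetry of its minimizers.

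In this paper we answer both questions for the standard subcritical model. Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let
\begin{equation}\label{W}
W(F)=\tfrac1p|F|^p+h(\det F),\qquad 2\le p<3,
\end{equation}
where $|\cdot|$ is the Euclidean norm and $h\in C^2(0,\infty)$ satisfies
\begin{equation}\label{h}
h\ge0,\qquad h''>0,\qquad \lim_{d\to0^+}h(d)=\lim_{d\to\infty}h(d)/d=\infty .
\end{equation}
Given a matrix $A$ with $\det A>0$, we minimize $\int_\Omega W(\nabla u)$ over
\[
\mathcal A_A=\Big\{u\in Ax+W_0^{1,p}(\Omega;\R^3):\ \det\nabla u>0\text{ a.e.},\ \int_\Omega\det\nabla u\le|\Omega|\det A\Big\}.
\]
The last condition says that the total cavity volume is nonnegative. Write $|\Omega|\W(A)$ for the infimum. By Vitali's covering theorem, $\W$ does not depend on $\Omega$. Inserting scaled competitors in the layers of a laminate shows that $\W$ is separately convex on positive diagonal matrices.

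Let $\lambda_c$ be the radial critical stretch and let $\lambda>\lambda_c$. For $A=\lambda I$ we prove that every minimizer has round cavities, and that only the radial solution on a ball has finitely many (Theorem \ref{sym}). For $A=\diag(\alpha,\lambda,\lambda)$, with $\alpha$ in an explicit interval $(g(\lambda),\lambda)$, we prove that the infimum is not attained (Theorem \ref{non}).

Both proofs require the exact value of the infimum. In Section \ref{s2} we build a minorant of $W$ from null Lagrangians. In Section \ref{s3} we construct a truncation that does not increase its integral, and in Section \ref{s4} we compute $\W(A)$. Section \ref{s5} treats the cases of equality. In Section \ref{s6} we show that radial cavitation is not always optimal for the separable energies of \cite{Ba}.

The closest precedent for the truncation is the scalar obstacle problem in the recent proof of Iwaniec's conjecture \cite{A+}; see also \cite{Gu}. The function $L_t$ below is a three dimensional analogue of the difference of the two branches of the Burkholder--\v Sver\'ak function treated there. We also use one step of a staircase laminate \cite{Fa} and Alexandrov's contact set argument. Packings of radial solutions go back to \cite{BM,Ha}.

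\section{The modified stored energy}\label{s2}
\subsubsection*{Radial solutions}
Write $W=f(|F|^2/2)+h(\det F)=\Phi(v_1,v_2,v_3)$. For a radial map $r(R)x/R$ we regard $g=r'$ as a function of $t=r/R$, and set
\[
\iota=t^2+\tfrac12g^2,\quad d=gt^2,\quad \beta=g+2t,\quad \mu=f'(\iota),\quad P=h'(d).
\]
The radial Cauchy stress is $T=\mu g/t^2+P$, and the equilibrium equation has the equivalent forms
\begin{equation}\label{ode}
\mu\beta'=-t^2P'-g\mu',\qquad T'=-2\mu(t+g)/t^3 .
\end{equation}
Consider the solution with $g(a)=a$. By \eqref{ode}, $-g'/2$ is the mean of $1,t/g,g/t$ with weights $\mu,f''g^2,h''t^4$. Hence, for $t>a$,
\[
0<g<t,\qquad \iota'\ge0,\quad \mu'\ge0,\quad d'<0,\quad P'<0 .
\]
Since $|T'|\le Ct^{p-4}$, the solution is global, $T(\infty)=P(\infty)$ is finite and $d(\infty)>0$. The difference $\delta$ of two solutions $T$ satisfies $|\delta'|\le Ct^{p-7}|\delta|$. Thus $T(\infty)$ is continuous and strictly increasing in $a$. It is negative for small $a$ and positive for large $a$, so it has a unique zero $\lambda_c$. From now on $a=\lambda_c$, and so $0<P\le Ct^{p-3}$. If $h$ is replaced by $h+\eps\zeta$ with $\zeta\in C_c^2(0,\infty)$, then $\lambda_c$ and $g$ vary continuously with $\eps$.

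For $\lambda>\lambda_c$, the radial cavitating solution $u_\lambda$ on the unit ball is given by $\ln R=-\int_\lambda^t(\tau-g(\tau))^{-1}d\tau$. Set
\begin{equation}\label{e}
e(t)=\Phi(g,t,t)+(t-g)\Phi_{,1}(g,t,t).
\end{equation}
The identity $3R^2\Phi=(R^3e(r/R))'$ (cf.\ \cite{Ba,NS}) and $T(\infty)=0$ show that $u_\lambda$ has mean energy $e(\lambda)$.

\subsubsection*{A family of null Lagrangians}
Every matrix has the form $F=Q_1\diag(v)Q_2$ with $Q_i\in SO(3)$ and $v_1\ge v_2\ge|v_3|$. We identify functions of $v$ with functions of $F$. We shall use von Neumann's inequality in the form $F:F'\le v(F)\cdot v(F')$ (see \cite{DM}). Put
\[
\rho=v_1+v_2+v_3=\max_{Q\in SO(3)}Q:F,\qquad m=v_2+v_3,\qquad D=(\det F)^+ .
\]
For $t\ge\lambda_c$, with all coefficients evaluated at $t$, let $k=(\beta-\rho)^+$ and
\begin{align*}
\ell_t&=f(\iota)+\mu\big(\tfrac12|v|^2-\iota-\tfrac12(\rho-\beta)^2\big)+h(d)+P(D-d),\\
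\hat\ell_t&=\ell_t+\tfrac12\mu k^2 .
\end{align*}
On positive definite symmetric matrices $\ell_t$ agrees with a null Lagrangian. It equals $W$ at $\diag(g,t,t)$, and $\ell_t(tI)=e(t)$. By convexity of $f$,
\begin{equation}\label{gap}
W-\hat\ell_t\ge\tfrac12\mu\big((\rho-\beta)^+\big)^2+h(D)-h(d)-P(D-d)\ge0\quad\text{if }D>0 .
\end{equation}
Let $G_t=\frac12|v|^2-\frac12(\rho-2t)^2-t^2$ and $L_t=t^2(\rho-2t)-D$. From \eqref{ode},
\begin{equation}\label{dot}
\partial_t\ell_t=\mu'G_t+|P'|L_t,\qquad
\partial_t\hat\ell_t=\mu'(G_t+\tfrac12k^2-gk)+|P'|(L_t+t^2k).
\end{equation}
If $v_3\ge0$, $0<\rho\le3\sigma$ and $L_\sigma=0$, then
\[
\textstyle\prod_i(x-v_i)=(x-\sigma)^2(x-\rho+2\sigma)-G_\sigma x .
\]
Taking $x=v_1$ shows that in this case
\begin{equation}\label{obl}
G_\sigma\ge0,\quad\text{with equality only if }v=(\sigma,\sigma,\rho-2\sigma).
\end{equation}

For $Z\in\R^3$ let $q(Z)=\frac12((\sum Z_i)^2-|Z|^2)$, and let $\Gamma$ be the convex cone $\{\sum Z_i\ge|Z|\}$. Its dual cone is $\{\sum N_i\ge\sqrt2|N|\}$. If $Z\in\Gamma$ and $\sum Z_i=1$, then $-\frac13\le Z_i\le1$.

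\begin{lem}\label{alg}
Let $Z\in\Gamma$ with $\sum Z_i=1$, and let $\partial$ denote the left derivative with respect to $v$ in the direction $Z$. Suppose $y=3t-\rho>0$, and set
\[
\omega=\frac{1-|Z|^2}{2-Z_1},\qquad \vartheta(r)=\max\{r/y,\ \omega1_{r>m}\}.
\]
Then $0\le\omega\le\frac12$ and
\[
\partial G_t+G_t/y\ge\tfrac12\omega y,\qquad \partial L_t+(L_t+t^2k)/y\ge t^2\vartheta(k).
\]
\end{lem}
\begin{proof}
The bound on $\omega$ follows from $2|Z|^2\ge2Z_1^2+(1-Z_1)^2\ge Z_1$. With $\xi=(t,t,t)-v$ we have $G_t=\frac12(|\xi|^2-y^2)$, and hence
\[
\partial G_t+G_t/y=|\xi-yZ|^2/(2y)+\tfrac12y(1-|Z|^2)\ge\tfrac12\omega y .
\]
The second inequality is immediate if $D=\partial D=0$. Otherwise $v_3\ge0$ and $\partial D=v^*\cdot Z$, where $v^*=(v_2v_3,v_1v_3,v_1v_2)$.

Choose $\sigma\in[\rho/3,\rho/2]$ with $L_\sigma=0$, and let $N_i=\sigma^2-v_i^*$ and $n=\sum v_i^*$. After scaling to $\sigma=1$, \eqref{obl} reads $n\le2\rho-3$. Therefore $\sum N_i\ge0$ and
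\[
\textstyle(\sum N_i)^2-2|N|^2=(2\rho-2)^2-(1+n)^2\ge0 .
\]
Thus $v^*\cdot Z\le\sigma^2$, and $y\,\partial L_t+L_t\ge t^3-\sigma^2(3t-2\sigma)\ge0$. This gives the lower bound $t^2k/y$.

It remains to obtain the lower bound $t^2\omega$ when $k>m$. Scale to $t=1$, so that $b=v_1+2m<2+g\le3$. We have
\[
(2-Z_1)(1-\omega-Z_3)=Z_1^2+Z_1Z_2+2Z_2^2\ge0 .
\]
Hence $Z_3\le1-\omega$, and likewise $Z_2\le1-\omega$, while $Z_1\le2(1-\omega)$. It follows that $\partial D\le(1-\omega)(v_1m+m^2/2)\le(1-\omega)b^2/6$. So it suffices to prove
\[
(1-\omega)(1-b^2/6)+(g-D)/y\ge0 .
\]
Here $D\le b^3/108$ and $3-b\le y\le3-b/2$. For $b\le2.1$ the first term exceeds $0.13$ and $D/y<0.1$. For $2.1\le b\le\sqrt6$ both terms are nonnegative. For $b\ge\sqrt6$ we use $g-D\ge b-\frac94$ and
\[
b-\tfrac94-(3-b/2)(b^2/6-1)=\tfrac1{12}(3-b)(3+3b-b^2)\ge0 .\qedhere
\]
\end{proof}

For $s\ge\lambda_c$ and $\rho\le3s$ define
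\[
V_s=\max\{\hat\ell_t:\ \max(\lambda_c,\rho/3)\le t\le s\},\qquad B_s=V_s-\ell_s\ge0 .
\]
The \emph{modified stored energy} is $V=\sup_sV_s$. By \eqref{gap}, $V\le W$ where $D>0$. Also $|V|\le C(1+|F|^p)$, because $P(t)D\le C\rho^p$ for $t\ge\rho/3$. We shall work in the compact convex sets
\[
K_s=\{\rho\le3s,\ \rho+v_1\le2\beta(s)\}=\{\rho\le3s,\ \rho-\beta(s)\le m/2\}.
\]

\begin{lem}\label{B}
(i) $B_s=0$ on $\partial K_s$.

(ii) If $v-v^0\in\Gamma$ and $\rho(v)\le3s$, then $B_s(v)\le B_s(v^0)$. If moreover $\rho(v)+m(v)=\beta(s)$, then $B_s(v)+\mu(s)q(v-v^0)\le B_s(v^0)$.
\end{lem}
\begin{proof}
(i) The case $\rho=3s$ is immediate. Otherwise $c=\rho-\beta(s)=m/2\le s$. With $g=g(s)$ we have $v_1=2s+g-c$, so that
\[
D\le v_1c^2\le s^2(g+c),\qquad G_s\ge(s-c)^2+2g(s-c).
\]
Thus $L_s,G_s\ge0$. Both $L_t$ and $G_t$ decrease for $t\ge\rho/3$, so they are nonnegative on $[\rho/3,s]$. If $k>0$, then
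\[
G_t+\tfrac12k^2-g(t)k=\tfrac12|v|^2-\iota(t)\ge\iota(s)-\iota(t)\ge0 .
\]
By \eqref{dot}, $\hat\ell_t$ is nondecreasing, and $V_s=\hat\ell_s=\ell_s$.

(ii) Let $v-v^0=zZ$ with $z>0$ and $\sum Z_i=1$. Fix an interior point of the segment, and let $t_0$ attain the maximum defining $V_s$ there. Put $\theta=\int_0^k\vartheta(r)dr$. Then $\theta\le k$ and $\theta\le k^2/(2y)+\omega^2y/2$. Since $\vartheta(r)$ is nonincreasing in $t$, Lemma \ref{alg}, \eqref{ode} and \eqref{dot} give
\[
(\mu\theta)'\le\mu'(\theta-g\vartheta(k))+|P'|t^2\vartheta(k)\le\partial\,\partial_t\ell_t+y^{-1}\partial_t\hat\ell_t .
\]
Integrate over $(t_0,s)$. The last term has nonpositive integral, by integration by parts, because $\hat\ell_t\le\hat\ell_{t_0}$ and $1/y$ decreases. (If $y(t_0)=0$, the boundary term there vanishes, since $\partial_t\hat\ell_t\ge-Cy$.) Using $\partial\hat\ell_t=\partial\ell_t-\mu k$ at $t_0$, we get
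\[
\partial(\ell_s-\hat\ell_{t_0})\ge\mu(s)\theta(s)\ge\mu(s)\,\omega\,(\beta(s)-\rho-m)^+ .
\]
The value $t_0$ remains admissible as we move towards $v^0$. So the Lipschitz function $B_s$ grows in that direction at least at this rate. Under the additional hypothesis, the rate at $v-rZ$ is $\mu(s)(1-|Z|^2)r$. Its integral over $(0,z)$ is $\mu(s)q(v-v^0)$.
\end{proof}

\section{Truncation of the deformation gradient}\label{s3}
We fix $s$ and write $\beta=\beta(s)$, $c=\rho-\beta$, and
\[
\mathcal E=\tfrac12|v|^2-\tfrac12c^2,\qquad U_s=V_s-P(s)D=\mu(s)\mathcal E+B_s+\text{const}.
\]
Let $\eta$ be the gauge of the convex hull of $SO(3)$, so that $w:M\le\eta(w)\rho(M)$. We call $w$ \emph{aligned} with $M$ if equality holds. If $m(M)>0$, there is a unique rotation $R$ with $R:M=\rho(M)$, and alignment means $w=\eta(w)R$.

Given $F$ and $M$, put $Z=v(M)-v(F)$ and
\[
\tau_F(M)=\max\big\{\rho-3s,\ c-m/2,\ \min\{c+m,\ \textstyle\sum Z_i-|Z|\}\big\},
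\]
with $\rho,c,m$ evaluated at $M$. If $\tau_F(M)=0$, then $-m\le c\le m/2$. If $m=0$, then $\tau_F=c$.

A pair $(M,w)$ is \emph{$F$-admissible} if $w$ is aligned with $M$, $\tau_F(M)\le0$, and $\tau_F(M)=0$ whenever $w\ne0$. For such a pair set $C=cR$ if $w\neq0$ and $C=c^+R$ if $w=0$. The coefficient vanishes when $m=0$. Finally, set $S=M-C$.

Suppose $w\ne0$. Then $v_i(S)=v_i(M)-c$, and von Neumann's inequality gives, for every $M'$,
\begin{equation}\label{breg}
\mathcal E(M)\le\mathcal E(M')+S:(M-M')+q(v(M)-v(M')).
\end{equation}
Each of the four functions defining $\tau_F$ increases strictly in the directions interior to $\Gamma$. So $q\le0$ on differences of zeros of $\tau_F$. Applying \eqref{breg} twice gives
\begin{equation}\label{mono}
(C-C'):(M-M')\le|M-M'|^2
\end{equation}
for any two $F$-admissible pairs with $w,w'\ne0$.

\begin{lem}\label{step}
Let $s\le s'\le s+1$ and $F\in K_{s'}$, and let $(M,w)$ be $F$-admissible with $w\ne0$. Then, locally uniformly in $s$,
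\[
U_s(M)\le V_{s'}(F)-P(s)D(F)+\mu(s)S:(M-F)+O((s'-s)^2).
\]
\end{lem}
\begin{proof}
By \eqref{breg} it suffices to bound $B_s(M)+\mu(s)q(Z)$ by $V_{s'}(F)-\ell_s(F)$, up to the stated error. If $Z\in\Gamma$, then $F\in K_s$, and the minimum in $\tau_F(M)$ is zero. Thus $q(Z)=0$ or $c+m=0$, and Lemma \ref{B}(ii) applies.

If $Z\notin\Gamma$, then $M\in\partial K_s$ and $B_s(M)=0$. Either $q(Z)\le0$ or $-Z\in\Gamma$. In the latter case $F\in K_{s'}$ forces $|Z|=O(s'-s)$. Finally, $V_{s'}(F)\ge\ell_s(F)$ if $\rho(F)\le3s$. Otherwise $V_{s'}\ge\ell_{\rho/3}\ge\ell_s-O((s'-s)^2)$ at $F$, because $G_t,L_t\ge0$ at $t=\rho/3$.
\end{proof}

All fields in the rest of this section are defined on the unit torus. For $0<\kappa<\frac13$ let
\[
\Lo=(1-3\kappa)\nabla\operatorname{div}+\kappa\Delta,
\]
acting on the rows of a matrix field. We approximate $\Lo$ by integral operators, as in peridynamics. Let $\gamma$ be $\frac25|y|^2$ times the standard Gaussian measure, and put
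\begin{gather*}
J(y)=(1-3\kappa)\Big(\frac{5\,y\otimes y}{2|y|^2}-\frac I2\Big)+\kappa I,\qquad
\delta_yw=\frac{w(\cdot+\eps y)-w}{\eps^2},\\
\Delta_\eps w=\int\delta_yw\,d\gamma,\qquad \Lo_\eps w=\int(\delta_yw)J\,d\gamma .
\end{gather*}
With $r=\eps^2|\xi|^2/2$, the matrix
\[
\Lambda=e^{-r}\xi\otimes\xi+\tfrac25\eps^{-2}\big(1-(1+r)e^{-r}\big)I
\]
is nonnegative. The symbols of $-\Delta_\eps$ and $-\Lo_\eps$ are $\operatorname{tr}\Lambda\asymp\min(|\xi|^2,\eps^{-2})$ and $(1-3\kappa)\Lambda+\kappa(\operatorname{tr}\Lambda)I$. Hence $\Delta_\eps w\to\Delta w$ and $\Lo_\eps w\to\Lo w$ in $L^2$ for $w\in H^2$, and
\begin{equation}\label{symb}
-\kappa\Delta_\eps\le-\Lo_\eps\le-(1-2\kappa)\Delta_\eps .
\end{equation}

The key property of the kernel is that every admissible pair satisfies
\begin{equation}\label{kato}
(M-CJ):X\le\beta\eta(X)\quad\text{for all }X,\quad\text{with equality at }X=w .
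\end{equation}
Indeed, $\operatorname{tr}J=1$, and the sum of any two eigenvalues of $J$ lies in $[-1,\frac32]$. So the sum of any two eigenvalues of the symmetric matrix $R^T(M-CJ)$ is nonnegative. For such a matrix $\rho$ equals the trace. This trace is at most $\beta$, and equals $\beta$ if $w\ne0$.

\begin{prop}\label{exist}
For $F\in L^\infty$ there is $w\in H^2$ such that, with $M=F+\Lo w-\kappa w$, the pair $(M,w)$ is $F$-admissible a.e. Moreover,
\begin{equation}\label{boch}
\int M:\Delta w\le\int C:\Lo w .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: approximate solutions.} Each matrix $Y$ is the sum of a unique $F$-admissible pair. To see this, note that the candidates for $M$ are the minimizers $M^r$ of $\frac12|M-Y|^2+r\rho(M)$, $r\ge0$. For $r\le m(Y)/2$ we have $v_i(M^r)=v_i(Y)-r$, and $\tau_F(M^r)$ decreases strictly. For larger $r$ we have $m(M^r)=0$, so $\tau_F(M^r)=\rho(M^r)-\beta$. This is nonincreasing and eventually negative, and it vanishes only if $M^r$ is the projection of $Y$ onto $\{\rho\le\beta\}$. Denote the resulting $M$ by $\pi_F(Y)$. It is bounded and has closed graph, so it is continuous in $(F,Y)$.

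Now $\Lo_\eps=\mathcal J-\frac25\eps^{-2}$ with $\mathcal J$ compact on $L^2$. By Schauder's theorem,
\[
M\mapsto\pi_F\big(F+\mathcal J(\kappa-\Lo_\eps)^{-1}(F-M)\big)
\]
has a fixed point among the $K_s$-valued fields. This gives admissible pairs $(M_\eps,w_\eps)$ with $M_\eps=F+\Lo_\eps w_\eps-\kappa w_\eps$.

\emph{Step 2: the weak limit.} By \eqref{symb}, $w_\eps$ and $\Delta_\eps w_\eps$ are bounded in $L^2$. Along a sequence, $M_\eps\rightharpoonup M$ with values in $K_s$, and $w_\eps\to w\in H^2$ in $L^2$ and a.e. The limit satisfies $M=F+\Lo w-\kappa w$. Bars will denote weak limits.

We have $w:M=\eta(w)\overline{\rho(M_\eps)}$. By convexity of $\rho$, $w$ is aligned with $M$, and $\overline{\rho(M_\eps)}=\rho(M)$ where $w\ne0$. Almost everywhere on $\{w=0\}$ we have $M=F$, and the pair is admissible. Where $w$ is not a nonnegative multiple of a rotation, eventually $m(M_\eps)=0$ and $\rho(M_\eps)=\beta$. There $m(M)=0$ and $\rho(M)=\beta$, so the pair is again admissible. It remains to prove that $M_\eps\to M$ strongly on the set $E$ where $w$ is a positive multiple of a rotation.

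\emph{Step 3: strong convergence.} Let $z_\eps=w_\eps-w$. Since $\int z_\eps:\Delta_\eps z_\eps\to0$, the quotients $\eps\delta_yz_\eps$ tend to zero in $L^2(dx\,d\gamma)$. Thus, when applied to $z_\eps$, both $\Delta_\eps$ and $\Lo_\eps$ commute with left multiplication by a $C^2$ field, up to errors tending to zero in $L^2$. Also $M_\eps-M=\Lo_\eps z_\eps+o(1)$. Applying \eqref{symb} to $z_\eps$ times a cutoff, and using \eqref{mono}, we get
\begin{equation}\label{H}
H:=\overline{M_\eps:\Delta_\eps z_\eps-C_\eps:(M_\eps-M)}\ \ge\ 2\kappa\,\overline{|M_\eps-M|^2}\quad\text{a.e. on }E .
\end{equation}

An $H^2$ function agrees with a $C^2$ function off a set of arbitrarily small measure, and has a second order Taylor expansion in the $L^2$ mean at a.e.\ point \cite[Ch.~3]{Zi}. Let $E'\subset E$ be a compact set on which $w$ agrees with a $C^2$ field. Polar decomposition and a cutoff give a $C^2$ field $Q$, with values in $[0,1]\cdot SO(3)$, which is a rotation near $E'$ and satisfies $Qw=\eta(w)I$ on $E'$. Take $X=Q(x)^T(Qw_\eps)(x+\eps y)$ in \eqref{kato}. Near $E'$ this gives
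\[
QM_\eps:\Delta_\eps(Qw_\eps)-QC_\eps:\Lo_\eps(Qw_\eps)\le\beta\Delta_\eps\eta(w_\eps).
\]
Hence, in the sense of distributions,
\[
QM:\Delta(Qw)-Q\overline{C_\eps}:\Lo(Qw)+H\le\beta\Delta\eta(w).
\]
Write $Qw=\hat\eta I+N$ with $N$ trace free. Near $E'$ we have $\eta(w)-\hat\eta=O(|N|)$. At a.e.\ $x\in E'$ we have $\nabla^2N(x)=0$, and the mean of $|N|$ over $B_r(x)$ is $o(r^2)$. Test with bump functions concentrating at such a point. Since $\operatorname{tr}QM=\rho(M)$ and $Q\overline{C_\eps}=(\rho(M)-\beta)I$ there, we obtain $\beta\Delta\hat\eta+H\le\beta\Delta\hat\eta$. So $H\le0$ a.e.\ on $E$, and \eqref{H} gives strong convergence.

Finally, take $X=w(x+\eps y)$ in \eqref{kato} for the limit pair, integrate in $x$ and $y$, and let $\eps\to0$. This is \eqref{boch}.
\end{proof}

For $\lambda\ge0$, a \emph{$\lambda$-sequence} is a sequence $F_j=\lambda I+\nabla\phi_j+r_j$, bounded in $L^\infty$, with $\phi_j$ periodic and $r_j\to0$ in $L^2$. The Helmholtz projection is bounded on $L^4$, so the solenoidal part of $F_j-\lambda I$ tends to zero in $L^3$. Hence $\int\det F_j\to\lambda^3$.

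\begin{prop}\label{asym}
Let $(F_j)$ be a $\lambda$-sequence. Apply Proposition \ref{exist} with $\kappa_j\to0$ and $\kappa_j\ge\|r_j\|_2$. Then a subsequence of $(M_j)$ is a $\lambda'$-sequence for some $\lambda'\in[0,\lambda]$, and
\[
\limsup\int S_j:(M_j-F_j)\le\mathcal E(\lambda'I)-\mathcal E(\lambda I).
\]
\end{prop}
\begin{proof}
We omit $j$. Split $w$ into its mean, its gradient part $w'$ and its solenoidal part $w''$. Both $\kappa w$ and $\Lo w=(1-2\kappa)\Delta w'+\kappa\Delta w''$ are bounded in $L^2$, and
\[
\int M:\Delta w''=\int(r+\kappa\Delta w''-\kappa w''):\Delta w''\ge\tfrac\kappa2\|\Delta w''\|_2^2-\tfrac\kappa2 .
\]
Therefore \eqref{boch} gives
\[
\int S:\Lo w\le\int M:(\Lo w-\Delta w)\le O(\kappa)-\tfrac\kappa3\|\Delta w''\|_2^2 .
\]
The left side is bounded, so $\kappa\Delta w\to0$. Along a subsequence, $\kappa w$ tends in $L^2$ to a constant matrix $N$. By alignment and Jensen's inequality, $N$ is aligned with $\lambda I-N$. Thus $\lambda I-N$ minimizes $\frac12|\cdot-\lambda I|^2+\eta(N)\rho$, and so it equals $\lambda'I$ with $0\le\lambda'\le\lambda$. Since $S:w=3\beta\eta(w)-2M:w$,
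\[
\int S:\kappa w\to(\lambda-\lambda')(3\beta-6\lambda')\ge\mathcal E(\lambda I)-\mathcal E(\lambda'I).
\]
The result follows from $M-F=\Lo w-\kappa w$.
\end{proof}

\section{The least energy}\label{s4}
We shall use one step of a staircase laminate. Let $\Psi$ be separately convex on $(0,\infty)^3$, and let $0<\alpha_i<t<t'$ and $\theta_i=(t'-t)/(t'-\alpha_i)$. Then
\begin{align}\label{lam}
\Psi(t,t,t)\le{}&\theta_1\Psi(\alpha_1,t,t)+(1-\theta_1)\theta_2\Psi(t',\alpha_2,t)\nonumber\\
&+(1-\theta_1)(1-\theta_2)\big[\theta_3\Psi(t',t',\alpha_3)+(1-\theta_3)\Psi(t',t',t')\big].
\end{align}

\begin{thm}\label{least}
Let $A=\diag(\alpha,\lambda,\lambda)$ with $\lambda>\lambda_c$ and $g(\lambda)\le\alpha\le\lambda$. Then $\W(A)=\ell_\lambda(A)$, and $\int_\Omega V(\nabla u)\ge|\Omega|\W(A)$ for every $u\in\mathcal A_A$.
\end{thm}
\begin{proof}
In the first part of the proof $\lambda\ge0$ is a variable. For $\lambda<\lambda_c$ put $e(\lambda)=\ell_{\lambda_c}(\lambda I)$. By \eqref{dot},
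\begin{equation}\label{dec}
e(\lambda)-\ell_s(\lambda I)=\int_{\max(\lambda,\lambda_c)}^s\big(3\mu'+|P'|(\lambda+2t)\big)(t-\lambda)^2dt,
\end{equation}
which is nonincreasing in $\lambda$. Let $\mathfrak m(s)$ be the infimum of
\[
\liminf_j\int U_s(F_j)+P(s)\lambda^3-e(\lambda)
\]
over all $\lambda\ge0$ and all $\lambda$-sequences with values in $K_s$. On $K_{\lambda_c}$ we have $U_{\lambda_c}=\frac12\mu|F|^2+\text{const}$. Jensen's inequality gives $\mathfrak m(\lambda_c)\ge0$.

Take a $\lambda$-sequence with values in $K_{s'}$, $s'>s$, along which the integrals converge, and truncate it by Proposition \ref{asym}. The inequality of Lemma \ref{step} holds a.e., since $M_j=F_j$ a.e.\ where $w_j=0$. We also have $P(s)\ge P(s')$ and $\liminf\int D(F_j)\ge\lambda^3$. Therefore
\begin{multline*}
\liminf\int U_s(M_j)+P(s)\lambda'^3-\ell_s(\lambda'I)\\
\le\lim\int U_{s'}(F_j)+P(s')\lambda^3-\ell_s(\lambda I)+O((s'-s)^2).
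\end{multline*}
By \eqref{dec}, $\mathfrak m(s)\le\mathfrak m(s')+O((s'-s)^2)$. Summing over finer and finer partitions gives $\mathfrak m(s)\ge0$ for all $s$.

Let $QV(F)$ be the infimum of the mean of $V(F+\nabla\phi)$ over Lipschitz maps $\phi$ vanishing on the boundary. It is independent of the domain and rank-one convex. A bounded gradient lies in $K_s$ for large $s$, and $P(s)\downarrow0$. Hence $QV(tI)\ge e(t)$.

Every $u\in Fx+W_0^{1,p}$ has Lipschitz approximations $u_j$ with the same boundary values and $\int_{\{u_j\ne u\}}(1+|\nabla u_j|^p)\to0$. By the growth of $V$, the mean of $V(\nabla u)$ is at least $QV(F)$. Taking $u=u_t$ gives $QV(tI)=e(t)$ for $t>\lambda_c$.

Now apply \eqref{lam} to $\Psi=QV-\ell_\lambda$, with $t=\lambda$, $\alpha_1=\alpha<\lambda$ and $\alpha_2=\alpha_3=g(\lambda)$. As $t'\downarrow t$, the two middle values of $\Psi$ are at most $W-\ell_\lambda=o(1)$, and the last is $O((t'-t)^2)$. Thus $QV(A)\ge\ell_\lambda(A)$, which proves the lower bounds. Convexity of $\W$ between $\alpha=g(\lambda)$ and $\alpha=\lambda$ gives $\W(A)\le\ell_\lambda(A)$.
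\end{proof}

\section{Symmetry and nonexistence of minimizers}\label{s5}
Let $\lambda>\lambda_c$ and $A=\diag(\alpha,\lambda,\lambda)$, where $\alpha=\theta g(\lambda)+(1-\theta)\lambda$ and $0\le\theta<1$. Let $\nu_\lambda$ be the probability distribution of $r/R$ for $u_\lambda$, and put $\nu=\theta\delta_\lambda+(1-\theta)\nu_\lambda$. Then $\W(A)=\int\Phi(g,t,t)\,d\nu$. Integrating $(R^2r)'$ and $((sR-r)^3)'$ gives $\int\beta\,d\nu=\operatorname{tr}A$ and, for $s>\lambda$,
\begin{equation}\label{mom}
\int_{t>s}(3s-\beta)\,d\nu=0,\qquad\int_{t\le s}(s-t)^2(s-g)\,d\nu=\det(sI-A).
\end{equation}

\begin{lem}\label{hess}
A minimizer $u$, extended by $Ax$, is the gradient of a convex function $\phi$. In $\Omega$ the eigenvalues of $\nabla u$ are $t,t,g(t)$, where $t=t(x)$ has distribution $\nu$.
\end{lem}
\begin{proof}
Replace $h$ by $h+\eps\zeta$, with $\zeta\in C_c^2(0,\infty)$, and let $g_\eps,\nu_\eps$ be the corresponding data. Convexity of $\W$ in $\alpha$ gives $\int\Phi(g_\eps,t,t)\,d\nu_\eps\ge\W(A)$. Theorem \ref{least} for the perturbed energy then yields
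\[
\frac\eps{|\Omega|}\int_\Omega\zeta(\det\nabla u)\ge\eps\int\zeta(g_\eps t^2)\,d\nu_\eps .
\]
Let $\eps\to0$ from both sides. Since $d$ is strictly decreasing, we find $\det\nabla u=d(t(x))$, where $t(x)$ has distribution $\nu$.

Theorem \ref{least} also gives $V(\nabla u)=W(\nabla u)$ a.e. By \eqref{gap} and strict convexity of $h$, this forces $\rho(\nabla u)\le\beta(t(x))$. But $\operatorname{tr}\nabla u\le\rho(\nabla u)$, and $\operatorname{tr}\nabla u$ and $\beta(t(x))$ have the same mean. So both inequalities are equalities. As $\det\nabla u>0$, the matrix $\nabla u$ is symmetric and positive definite.

Moreover $L_t(\nabla u)=0$, so \eqref{obl} gives $\frac12|\nabla u|^2\ge\iota(t)$. Since the mean energy is $\int\Phi(g,t,t)\,d\nu$, equality holds a.e. The eigenvalues are now given by \eqref{obl}.
\end{proof}

Normalize $\phi$ so that $\varphi=\phi-\frac12Ax\cdot x$ has compact support.

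\begin{prop}\label{balls}
For $s\ge\lambda$ there are nested open sets $E_s\subset\Omega$, equal to $\{t>s\}$ up to null sets, whose components are balls. On the boundary of each component, $\phi$ is differentiable and $u=sx+\mathrm{const}$. Moreover $\varphi=0$ outside $E_\lambda$.
\end{prop}
\begin{proof}
For $s>\lambda$ let $\chi=\frac s2|x|^2-\phi$, let $\hat\chi$ be its convex envelope, and set $E_s=\{\hat\chi<\chi\}$. This set is open and bounded. A point lies outside it exactly when a paraboloid with Hessian $sI$ lies above $\phi$ and touches $\phi$ at that point. Hence $E_s=\bigcup_{s'>s}E_{s'}$. We use this formula to define $E_\lambda$.

Since $\chi$ is semiconcave and superlinear, $\hat\chi\in C^{1,1}$ (see \cite{KK}). Almost everywhere in $E_s$ we have $\det\nabla^2\hat\chi=0$. Almost everywhere outside $E_s$ we have $sI-\nabla u=\nabla^2\hat\chi\ge0$.

Let $j=0$ on $\{t>s\}$ and $j=\det(sI-\nabla u)\ge0$ elsewhere. Then $\det\nabla^2\hat\chi=j1_{\R^3\setminus E_s}$. The integral of $\det\nabla^2\hat\chi-\det(sI-A)$ vanishes, and by \eqref{mom} so does that of $j-\det(sI-A)$. Thus $\int_{E_s}j=0$. It follows that $E_s\subset\Omega$, and that $E_s=\{t>s\}$ up to a null set. Using \eqref{mom} again,
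\[
\int_{E_s}\Delta\hat\chi=\int_{E_s}\Delta\chi=\int_{\{t>s\}}(3s-\beta)=0 .
\]
So $\hat\chi$ is affine on each component of $E_s$.

Fix $x_0\in E_s$ and let $\Omega_s$ be its component. On $\Omega_s$ the function $\frac s2|x|^2-\hat\chi$ equals a paraboloid $Q_s$, and $Q_s\ge\phi$ on $\R^3$. That function is the infimum of all paraboloids with Hessian $sI$ above $\phi$, so it is nonincreasing in $s$. If $s'>s$ and $x_0\in E_{s'}$, then $Q_s\ge Q_{s'}$ on $\Omega_{s'}$, whereas $Q_s=\phi\le Q_{s'}$ on $\partial\Omega_s$. The set $\{Q_s>Q_{s'}\}$ is an open ball, and therefore
\[
\Omega_{s'}\subset\{Q_s>Q_{s'}\}\subset\Omega_s .
\]
Each component of $E_s$, $s\ge\lambda$, is thus a bounded increasing union of balls, hence a ball. For $s>\lambda$ we have $u=\nabla Q_s$ on its boundary.

Finally, if $x\notin E_\lambda$, then letting $s\downarrow\lambda$ gives
\[
\varphi(x+y)\le\varphi(x)+\nabla\varphi(x)\cdot y+\tfrac12(\lambda-\alpha)y_1^2\qquad(y\in\R^3).
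\]
Since $\varphi$ is bounded, $x$ maximizes $\varphi$ on the plane through $x$ normal to $e_1$. The same holds for distant points of that plane, where $\varphi=0$. Hence $\varphi\le0$ everywhere, and $\varphi$ and $\nabla\varphi$ vanish outside $E_\lambda$. The relation $u=sx+\text{const}$ passes to the limit $s\downarrow\lambda$, because $\partial\phi$ has closed graph.
\end{proof}

The cavity that $u=\nabla\phi$ opens at $x$ is the subdifferential $\partial\phi(x)$, when this is not a single point. We say that $u$ has \emph{finitely many cavities} if the singular part of its distributional determinant is carried by a finite set.

\begin{thm}\label{sym}
Let $W$ be given by \eqref{W}--\eqref{h}, and let $A=\lambda I$ with $\lambda>\lambda_c$. Minimizers exist on every $\Omega$. Each has the structure given in Lemma \ref{hess} and Proposition \ref{balls}, and each of its cavities is a round ball. If a minimizer has finitely many cavities, then $\Omega$ is a ball and the minimizer is the radial solution about its centre.
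\end{thm}
\begin{proof}
A Vitali packing of $\Omega$ by scaled copies of $u_\lambda$ is a minimizer, by Theorem \ref{least}. Let $u$ be any minimizer and let $B$ be a component of $E_s$, with $u=sx+b$ on $\partial B$. We claim that
\[
\partial\phi(\overline B)=s\overline B+b .
\]
One inclusion follows from monotonicity of $\partial\phi$. The other follows by minimizing $\phi(x)-(sy+b)\cdot x$ over $\overline B$, for $y\in B$. A point $x$ at which $\phi$ is not differentiable lies in every $E_s$, and its components shrink to $x$. So $\partial\phi(x)$ is a decreasing intersection of closed balls, and is a ball.

By mollification, the distributional determinant of $u$ is the Monge--Amp\`ere measure of $\phi$. Since $s^3>\det\nabla u$, its singular part charges every component of $E_s$. With finitely many cavities, each $E_s$ therefore has finitely many components. A Lipschitz domain cannot be filled, up to a null set, by a finite family of two or more disjoint balls. Hence $\Omega=E_\lambda$ is a ball.

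Suppose that two points lie in different components of some $E_s$, and let $s_*>\lambda$ be the least such $s$. As $s\uparrow s_*$, their common component decreases to a ball. Since $\nu$ has no atoms, this ball is filled by finitely many, and at least two, components of $E_{s_*}$. This is impossible, so each $E_s$ is a single ball.

The function $\chi-\hat\chi$ has compact support, so $\int_{E_s}(\beta(t)-3s)\psi=0$ for every affine $\psi$. Differentiating in $s$ shows that $X(s)=\int_{E_s}\psi$ satisfies $(\beta(s)-3s)X'=3X$. Taking $\psi=1$ and $\psi=x_i$, we see that the balls are concentric. Their radii are fixed by $\nu$. Thus $\Delta\phi=\beta(t(x))$ is the same as for the radial solution, and the two maps coincide.
\end{proof}

\begin{thm}\label{non}
Let $W$ be given by \eqref{W}--\eqref{h}, and let $A=\diag(\alpha,\lambda,\lambda)$ with $\lambda>\lambda_c$ and $g(\lambda)<\alpha<\lambda$. Then, for every $\Omega$, the energy has no minimizer in $\mathcal A_A$.
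\end{thm}
\begin{proof}
Suppose $u$ is a minimizer. The set $\Omega\setminus E_\lambda$ has measure $\theta|\Omega|>0$. By Lemma \ref{hess}, $\det\nabla u=g(\lambda)\lambda^2$ a.e.\ on it. But $\varphi$ vanishes on this set, so $\nabla u=A$ a.e.\ there. This contradicts $\alpha>g(\lambda)$.
\end{proof}

The infimum is approached by laminates containing finitely many radial cavities. Theorem \ref{non} therefore holds in every subclass of $\mathcal A_A$ containing these maps. In particular, imposing condition (INV) of \cite{MS} does not restore existence.

\section{Cavitation below the radial critical load}\label{s6}
We now consider the separable energies
\begin{equation}\label{sep}
\Phi=\tfrac1p(v_1^p+v_2^p+v_3^p)+h(v_1v_2v_3),\qquad2<p<3,
\end{equation}
with $h\in C^3$ satisfying \eqref{h}. Their growth excludes the filamentary voids of \cite{JS}. Put $X=(t^{p-1}-g^{p-1})/(t-g)$. The radial equation is
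\[
\Phi_{,11}g'=-2(X+h''gt^3),\qquad\text{or}\qquad T'=-\frac{2(t^p-g^p)}{t^3(t-g)} .
\]
As in Section \ref{s2}, the solution with $g(a)=a$ is global, and $\lambda_c$ is determined by $T(\infty)=0$. The mean radial energy is \eqref{e}, with $e'=3\Phi_{,1}$ and $e''=6(\Phi_{,1}-\Phi_{,2})/(t-g)$.

\begin{thm}
Suppose that, at $(g(t),t,t)$ for some $t>\lambda_c$,
\begin{equation}\label{bad}
(X+h''gt^3)^2>\Phi_{,11}\Phi_{,22}.
\end{equation}
Then the radial cavitating solution is not a minimizer for any $\lambda\in(\lambda_c,t]$. Moreover, $\lambda x$ is not a minimizer for $\lambda<\lambda_c$ close to $\lambda_c$. For every $p\in(2,3)$ there are smooth $h$ satisfying \eqref{h} and \eqref{bad}.
\end{thm}
\begin{proof}
Let $\ell$ be the symmetric, separately affine function whose restriction to the diagonal is the cubic Taylor polynomial of $e$ at $t$. Then $\Phi-\ell$ and its gradient vanish at $(g,t,t)$. Its Hessian in the first two variables has diagonal entries $\Phi_{,11},\Phi_{,22}$ and off-diagonal entry $\Phi_{,12}-e''/6=X+h''gt^3$. By \eqref{bad}, this Hessian is negative on some vector $(z,1)$.

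Apply \eqref{lam} to $\Psi=\W-\ell$, with
\[
t'=t+\delta,\qquad\alpha_1=g(t),\quad\alpha_2=g(t)+z\delta,\quad\alpha_3=g(t').
\]
The four values on the right are at most $0$, $-c_0\delta^2$, $o(\delta^2)$ and $o(\delta^3)$ respectively, where $c_0>0$. Hence $\W(tI)<e(t)$.

For $\lambda_c<\lambda\le t$, insert a better competitor in the core $\{r/R>t\}$ of the radial solution. The volume fraction of this core is $\exp(-3\int_\lambda^t(\tau-g)^{-1}d\tau)$. Since $g'(\lambda_c)=-2$, it is at least a positive multiple of $\lambda-\lambda_c$. Thus, for some $c_1>0$,
\[
\W(\lambda I)\le e(\lambda)-c_1(\lambda-\lambda_c)\le W(\lambda I)-c_1(\lambda-\lambda_c).
\]
A separately convex function touched from above by a differentiable function is differentiable at the contact point, with the same gradient \cite{BKK}. So $\W(\lambda_cI)<W(\lambda_cI)$, and this inequality persists nearby by continuity.

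For an example, take $a=1$ and a smooth convex $h$, with the growth in \eqref{h}, that is affine near $1$. For $t$ slightly above $1$ we have $h''(gt^2)=0$. Writing $t/g=e^{2z}$, \eqref{bad} becomes $\sinh((p-1)z)>(p-1)\sinh z$, which holds because $p>2$. The inequality persists after adding $\eps d^2$ to $h$ for small $\eps>0$. Adding an affine function to $h$ leaves $g$ unchanged, and we choose it so that $T(\infty)=0$ and $h\ge0$.
\end{proof}

\section{Concluding Remarks}
For the energy \eqref{W}, hydrostatic data force spherical cavities, while an arbitrarily small change of the data can destroy existence. Some modification of the energy or of the admissible class, such as those in \cite{MS,HM,SS00}, is therefore necessary for a general existence theory.

We have not determined $\W(A)$ for general triaxial data, and we do not know whether a cavitating minimizer can exist for any nonhydrostatic $A$. We have also not treated the critical exponent $p=3$ of \cite{NS}. For \eqref{sep}, it remains open whether the radial solution is a minimizer when \eqref{bad} fails for every $t$.

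\begin{thebibliography}{99}
\bibitem{A+} A. Agazzi et al., \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.
\bibitem{Ba} J. M. Ball, \emph{Discontinuous equilibrium solutions and cavitation in nonlinear elasticity}, Phil. Trans. R. Soc. Lond. A 306, 557--611, 1982.
\bibitem{BKK} J. M. Ball, B. Kirchheim and J. Kristensen, \emph{Regularity of quasiconvex envelopes}, Calc. Var. 11, 333--359, 2000.
\bibitem{BM} J. M. Ball and F. Murat, \emph{$W^{1,p}$-quasiconvexity and variational problems for multiple integrals}, J. Funct. Anal. 58, 225--253, 1984.
\bibitem{BD} J. J. Bevan and J. H. B. Deane, \emph{A calibration method for estimating critical cavitation loads from below in 3D nonlinear elasticity}, arXiv:1707.08532.
\bibitem{BZ} J. J. Bevan and C. I. Zeppieri, \emph{A simple sufficient condition for the quasiconvexity of elastic stored-energy functions in spaces which allow for cavitation}, arXiv:1507.02622.
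\bibitem{DM} B. Dacorogna and P. Mar\'echal, \emph{Convex $SO(N)\times SO(n)$-invariant functions and refinements of von Neumann's inequality}, Ann. Fac. Sci. Toulouse 16, 71--89, 2007.
\bibitem{Fa} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e C 20, 889--909, 2003.
\bibitem{Gu} A. Guerra, \emph{Quasiconvexity of the Burkholder function on symmetric matrices}, arXiv:2608.23388.
\bibitem{Ha} Z. Hashin, \emph{Large isotropic elastic deformation of composites and porous media}, Int. J. Solids Struct. 21, 711--720, 1985.
\bibitem{HM} D. Henao and C. Mora-Corral, \emph{Invertibility and weak continuity of the determinant for the modelling of cavitation and fracture in nonlinear elasticity}, Arch. Ration. Mech. Anal. 197, 619--655, 2010.
\bibitem{HS} D. Henao and S. Serfaty, \emph{Energy estimates and cavity interaction for a critical-exponent cavitation model}, Comm. Pure Appl. Math. 66, 1028--1101, 2013.
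\bibitem{JS} R. D. James and S. J. Spector, \emph{The formation of filamentary voids in solids}, J. Mech. Phys. Solids 39, 783--813, 1991.
\bibitem{KK} B. Kirchheim and J. Kristensen, \emph{Differentiability of convex envelopes}, C. R. Acad. Sci. Paris 333, 725--728, 2001.
\bibitem{MSS} S. M\"uller, J. Sivaloganathan and S. J. Spector, \emph{An isoperimetric estimate and $W^{1,p}$-quasiconvexity in nonlinear elasticity}, Calc. Var. 8, 159--176, 1999.
\bibitem{MS} S. M\"uller and S. J. Spector, \emph{An existence theory for nonlinear elasticity that allows for cavitation}, Arch. Ration. Mech. Anal. 131, 1--66, 1995.
\bibitem{NS} P. V. Negr\'on-Marrero and J. Sivaloganathan, \emph{Infinite energy cavitating solutions: a variational approach}, arXiv:2112.10631.
\bibitem{SS00} J. Sivaloganathan and S. J. Spector, \emph{On the existence of minimizers with prescribed singular points in nonlinear elasticity}, J. Elasticity 59, 83--113, 2000.
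\bibitem{SS08} J. Sivaloganathan and S. J. Spector, \emph{Energy minimising properties of the radial cavitation solution in incompressible nonlinear elasticity}, J. Elasticity 93, 177--187, 2008.
\bibitem{SS10} J. Sivaloganathan and S. J. Spector, \emph{On the symmetry of energy-minimising deformations in nonlinear elasticity II}, Arch. Ration. Mech. Anal. 196, 395--431, 2010.
\bibitem{Zi} W. P. Ziemer, \emph{Weakly Differentiable Functions}, Springer, 1989.
\end{thebibliography}
\end{document}
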